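\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\mathfrak d}
\newcommand{\1}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Langer's formula in the thermodynamic limit]{Langer's formula for the explosion rate of a stochastic heat equation in the thermodynamic limit}
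\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 35B44, 82C26}
\keywords{Random perturbations, blow-up, metastability, nucleation, Eyring--Kramers law}

\begin{abstract}
We consider the equation $\partial_tU=\partial_x^2U-U+U_+^p+\ve\dot W$, $p>1$, driven by space-time white noise on a circle of length $L$. For every $\ve>0$ we prove that the probability of no explosion before time $T$ decays exponentially in $LT$, with a limiting rate $\gamma(\ve)$. We then show that, as $\ve\to0$, this rate is given by Langer's nucleation formula, prefactor included. The asymptotics hold whenever $L,T\gg|\log\ve|$, with no upper bound on either. As a consequence, the explosion time obeys an Eyring--Kramers law and is asymptotically exponential in exponentially large volumes.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the explosion time $\tau$ of the stochastic PDE
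\begin{equation}\label{spde}
\left\{\begin{array}{ll}
\partial_tU=\partial_x^2U+g(U)+\ve\dot W, & t>0,\ x\in\T_L=\R/L\mathbb Z,\\
U(0,\cdot)=u_0.
\end{array}\right.
\end{equation}
The reaction term is $g(u)=u_+^p-u$ with $p>1$, and $\dot W$ is space-time white noise. For $\ve=0$ the equation is the gradient flow of
\[
S(u)=\int\Big(\frac{(u')^2}{2}+\frac{u^2}{2}-\frac{u_+^{p+1}}{p+1}\Big)dx .
\]
The origin is a stable equilibrium, while large positive data blow up in finite time. On the real line, the other equilibria in $H^1$ are the translates of the \emph{critical droplet}
\[
Q(x)=\Big(\frac{p+1}{2}\,\sech^2\frac{(p-1)x}{2}\Big)^{\frac1{p-1}} .
\]

Groisman and Saglietti \cite{GS} studied a discretized heat equation with the reaction $g$ acting at the boundary. They showed that noise forces explosion, found the exponential order of the explosion time, and obtained an exponential limit law. They also predicted this behavior for the heat equation with source $u_+^p$. On a fixed interval, almost sure explosion was proved in \cite{FBG}. The exponential order and the limit law were established in \cite{GSS} for the source $|u|^{p-1}u$ with $1<p<5$.

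The physical theory behind these results is about large systems. It is due to Langer \cite{La} (see \cite{BL} for the overdamped one-dimensional case), and for \eqref{spde} it predicts the following.
\begin{enumerate}[(i)]
\item The metastable state is destroyed by the appearance, somewhere in the system, of a droplet close to a translate of $Q$.
\item Such droplets appear at a well defined rate per unit of time and of length. This rate is a property of the infinite system at the given noise level.
\item For small noise the rate is asymptotic to
\begin{equation}\label{langer}
\Gamma_\ve=\frac{\lambda}{2\pi}\,\frac{\|Q'\|_{L^2}}{\sqrt\pi\,\ve}\,
\Big|\frac{\det S''(0)}{\det' S''(Q)}\Big|^{1/2}e^{-2S(Q)/\ve^2},
\end{equation}
where $-\lambda$ is the negative eigenvalue of $S''(Q)$ and $\det'$ omits the zero eigenvalue.
\end{enumerate}
Formulas of this type are in constant use in physics, and are still being tested numerically \cite{HG}. Their rigorous counterpart is the Eyring--Kramers law. It was proved for diffusions in \cite{BEGK}, and for stochastic Allen--Cahn equations in \cite{BG,Bar,BDW,BD}. All of these works send the noise to zero in a fixed volume, whereas (ii) and (iii) ask for the opposite order of limits. In growing volumes, the invariant measure of the Allen--Cahn equation was analyzed in \cite{OWW}. For lattice models, nucleation in exponentially large boxes is treated in \cite{BHS,Bal}, under an upper bound on the volume, and the relaxation time of the infinite planar Ising model is computed on the logarithmic scale in \cite{SS}. We know of no earlier proof of (ii) and (iii) for a stochastic PDE.

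Our purpose is to prove both statements for \eqref{spde}, for every $p>1$. Blow-up is well suited to the question, because the rate can be defined without choosing a boundary for the metastable region. We show that
\[
\gamma(\ve)=-\lim_{L,T\to\infty}\frac{\log P(\tau>T)}{LT}
\]
exists for every $\ve>0$, and that $\gamma(\ve)/\Gamma_\ve\to1$ as $\ve\to0$. In fact the limits may be taken in any order, or jointly, as long as $L$ and $T$ are large compared with $|\log\ve|$.

The main obstacle is that a very large system is never close to an equilibrium. Subcritical droplets are exponentially more frequent than critical ones, some droplets linger near $Q$, and survival may itself be an extremely unlikely event. We deal with this by a pathwise argument. It shows that the solution survives if it survives separately, with a slightly increased forcing, in each box of a space-time covering. Gaussian correlation inequalities then reduce the problem to a single box of logarithmic size. There we compute the probability of explosion from an exact formula for the flux through a level set of $\int u_+^{p+1}$.

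Several ingredients come from elsewhere. Absorbing errors in a small increase of the forcing is the sprinkling of percolation theory. Decoupling distant regions by an improved H\"older inequality goes back to constructive field theory \cite{GRS}, and the flux computation is a version of the reactive flux method \cite{Ch}. Other sources are credited where they are used. Our proofs rely on the convexity of $u_+^p$ and on the continuity of solutions in dimension one. They do not cover double-well potentials or higher dimensions.

Section \ref{sec:def} contains the definitions and the statements. Section \ref{sec:det} collects the deterministic results, including the passage from boxes to the whole circle. The existence of $\gamma(\ve)$ is proved in Section \ref{sec:fixed}. In Section \ref{sec:box} we compute the probability of explosion in one box, and in Section \ref{sec:meta} we deduce Langer's formula and the law of $\tau$.

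\section{Definitions and results}\label{sec:def}

\subsection{Solutions and their localization}

We write $f(u)=u_+^p$, $A=1-\partial_x^2$, $\LL=\partial_t+A$ and $\HH=[0,\infty)\times\R$. Functions on $\T_L$ are regarded as periodic functions on $\R$. The scalar products of $L^2(\R)$ and $H^1(\R)$ are $\ip uv$ and $\ip uv_A=\ip{Au}v$. The inverse $\KK$ of $\LL$ is the convolution with
\[
\mathcal G(t,x)=(4\pi t)^{-1/2}e^{-t-x^2/4t}\,\1_{\{t>0\}},
\]
which is a probability density on $\R^2$ with exponential tails.

Let $Y$ be continuous on $\HH$ and bounded on bounded time intervals. We denote by $v[Y]$ the minimal solution of $v=\KK[\1_\HH f(v+Y)]$, that is, the increasing limit of the Picard iterates started at $0$. It is the unique mild solution of $\LL v=f(v+Y)$, $v(0)=0$, up to its blow-up time $\tau(Y)$. We have $\tau(Y)>T$ exactly when $v[Y]$ is bounded on $[0,T]\times\R$.

Let $X^L$ be the solution of $\LL X^L=\ve\dot W$ on $\T_L$ with $X^L(0)=0$. Let $X=\ve\KK\dot W$ be the stationary solution of the same equation on $\R^2$. Both are continuous Gaussian fields with nonnegative covariance.

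Initial data are taken from the set $D_0$ of those $u_0\in C_c(\R)$ for which the solution of the deterministic equation on $\R$ is global and tends uniformly to zero. We regard $u_0$ as a datum on $\T_L$ by periodization, and write $\bar u^L(t)$ for the image of the periodized function under $e^{-tA}$. The solution of \eqref{spde} and its explosion time are then
\[
U=Y^L+v[Y^L],\qquad \tau=\tau(Y^L),\qquad\text{where } Y^L=X^L+\bar u^L .
\]

\begin{defi}
A \emph{box} of side $\ell\in\mathbb N$ is a set $B=[t_0,t_0+\ell]\times I\subset\HH$, where $I$ is a closed interval of length $\ell$. Its \emph{slabs} are the sets $[t_0+j,t_0+j+1]\times I$, $j=0,\dots,\ell-1$. For $Y\in C(B)$ we let $v_B[Y]$ be the minimal solution of $v=\KK[\1_Bf(v+Y)]$, and we put
\[
\M_B(Y)=\sup v_B[Y]\in[0,\infty],\qquad \|Y\|_B=\max_B|Y|.
\]
\end{defi}

The Picard iteration shows that $\M_B$ is nondecreasing, convex and lower semicontinuous. It also gives $v_B[Y]\le v[Y]$, so that
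\begin{equation}\label{necessary}
\tau(Y)>T\quad\Longrightarrow\quad \M_B(Y)<\infty\ \text{ for every box }B\subset[0,T]\times\R .
\end{equation}

Differential inequalities are understood in the sense of distributions. The letters $c,C$ denote positive constants which depend only on $p$, on $u_0$ and on constants fixed before.

\subsection{Gaussian estimates}

We use four known facts about Gaussian measures.

\smallskip
\noindent\textbf{(G1)} \emph{Isoperimetry} \cite{Bor}. Let $\xi$ be a centered Gaussian vector in a separable Banach space, with Cameron--Martin norm $|\cdot|$. Let $\dd(\xi)=\min\{|k|:\|\xi-k\|\le2E\|\xi\|\}$. Then $P(\dd(\xi)>s)\le e^{-s^2/2}$. In particular $P(\|\xi\|>sE\|\xi\|)\le e^{-cs^2}$ for $s\ge4$. For $X$ and $X^L$ the Cameron--Martin norm is $\ve^{-1}\|\LL k\|_{L^2}$, with the condition $k(0)=0$ in the second case.

\smallskip
\noindent\textbf{(G2)} \emph{Shifts}. By the Cameron--Martin formula and H\"older's inequality, a shift by $k$ changes $\sqrt{-2\log P(\xi\in\mathcal E)}$ by at most $|k|$. Thus, for a box $B$ of side $\ell$, a Borel set $\mathcal E\subset C(B)$ and $\eta\in\R$,
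\[
\Big|\sqrt{-\log P(X+\eta\in\mathcal E)}-\sqrt{-\log P(X\in\mathcal E)}\Big|\le C\ell|\eta|/\ve .
\]

\smallskip
\noindent\textbf{(G3)} \emph{Association} \cite{Pi}. For a continuous Gaussian field with nonnegative covariance, decreasing events $\mathcal E_i$ satisfy $P(\bigcap_i\mathcal E_i)\ge\prod_iP(\mathcal E_i)$.

\smallskip
\noindent\textbf{(G4)} \emph{Decoupling} \cite[Theorem 1]{CDP}. Let $\xi_1,\dots,\xi_N$ be centered and jointly Gaussian vectors. Suppose that $\Var\sum_il_i(\xi_i)\le\vartheta\sum_i\Var l_i(\xi_i)$ for all linear forms $l_i$. Then
\[
P(\xi_i\in\mathcal E_i\text{ for all }i)\le\prod_iP(\xi_i\in\mathcal E_i)^{1/\vartheta}.
\]
By approximation this extends to continuous fields, the $l_i$ being finite combinations of point evaluations.

\subsection{Main results}

Throughout, $p>1$ is arbitrary. The first theorem gives the explosion rate per unit length of the infinite system. It does not require small noise.

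\begin{teo}\label{thm:rate}
For every $\ve>0$ there is $\gamma(\ve)\in(0,\infty)$ such that, for all $u_0\in D_0$,
\[
\lim_{\min\{L,T\}\to\infty}\frac{1}{LT}\log P_{u_0}(\tau>T)=-\gamma(\ve).
\]
\end{teo}

The determinants in \eqref{langer} can be computed (see Lemma \ref{lem:spec}). The outcome, which we take as the definition of $\Gamma_\ve$, is
\begin{equation}\label{Gamma}
\Gamma_\ve=\frac{(p-1)(p+3)\,(2p+2)^{\frac1{p-1}}}{2\,(2\pi)^{3/2}\,\ve}\;e^{-\Delta/\ve^2},
\qquad \Delta=2S(Q)=\frac{p-1}{p+1}\int_\R Q^{p+1}.
\end{equation}
For instance, $\Gamma_\ve=6\pi^{-3/2}\ve^{-1}e^{-8/(3\ve^2)}$ when $p=3$. Our main result is the following.

\begin{teo}\label{thm:main}
Let $L=L_\ve$ and $T=T_\ve$ be any functions such that $\min\{L,T\}/|\log\ve|\to\infty$ as $\ve\to0$. Then
\[
-\log P_0(\tau>T)=(1+o(1))\,\Gamma_\ve LT .
\]
For every $u_0\in D_0$ we have $-\log P_{u_0}(\tau>T)=(1+o(1))\,\Gamma_\ve LT+o(1)$.
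\end{teo}

Since no upper bound is imposed on $L$ or $T$, we may let them go to infinity first.

\begin{cor}[Langer's formula]\label{cor:langer}
We have $\displaystyle\lim_{\ve\to0}\gamma(\ve)/\Gamma_\ve=1$.
\end{cor}

The last result describes the law of the explosion time.

\begin{teo}\label{thm:law}
Let $u_0\in D_0$. Suppose that $L/|\log\ve|\to\infty$ and $\Gamma_\ve L|\log\ve|\to0$. Then $\Gamma_\ve L\tau$ converges in law, and with all its moments, to an exponential variable of mean one. In particular,
\[
E_{u_0}\tau=\frac{1+o(1)}{\Gamma_\ve L}.
\]
\end{teo}

\begin{rem}
The upper bound on $L$ in Theorem \ref{thm:law} is optimal up to the logarithm. Suppose that $\Gamma_\ve L\to\infty$ and $L\le e^{C/\ve^2}$. With probability tending to one, $X^L$ is bounded by a constant on $[0,1]\times\R$. Hence $\tau\ge c$, and $\Gamma_\ve L\tau\to\infty$ in probability.
\end{rem}

\section{The deterministic equation}\label{sec:det}

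\subsection{The critical droplet}

Recall that $AQ=Q^p$. We set
\[
Q_y=Q(\cdot-y),\quad m=\|Q\|_A^2=\int Q^{p+1},\quad F_*=\frac m{p+1},\quad b=\|Q'\|_A,\quad H=A-pQ^{p-1}.
\]
Thus $\Delta=m-2F_*$. The operator $H$ is of P\"oschl--Teller type, and the next lemma is classical.

\begin{lema}\label{lem:spec}
Let $n=2/(p-1)$. There is an orthonormal basis $(e_j)_{j\ge0}$ of $H^1(\R)$, with $e_0=Q/\sqrt m$ and $e_1=-Q'/b$, such that
\[
pQ^{p-1}e_j=\theta_jAe_j,\qquad \theta_j=\frac{(n+1)(n+2)}{(n+j)(n+j+1)} .
\]
In particular $\theta_0=p$ and $\theta_1=1>\theta_2$. The negative spectrum of $H$ consists of the simple eigenvalue $-\lambda=-(p-1)(p+3)/4$, whose $L^2$-normalized eigenfunction $\varphi$ is a positive multiple of $Q^{(p+1)/2}$. Finally, with $\Pi=\prod_{j\ge2}(1-\theta_j)$ and $\sigma=\ve/\sqrt2$,
\begin{equation}\label{kappa}
\Gamma_\ve=\frac\kappa\sigma\,e^{-\Delta/2\sigma^2},\qquad \kappa=\frac{\lambda b}{(2\pi)^{3/2}\sqrt{(p-1)\Pi}} .
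\end{equation}
\end{lema}

\begin{proof}
In the variable $y=x/n$ the eigenvalue equation reads
\[
-e''+n^2e=\theta^{-1}(n+1)(n+2)\sech^2(y)\,e .
\]
The substitution $e=\sech^n(y)P(\tanh y)$ turns it into Gegenbauer's equation, which has a polynomial solution of degree $j$ for $\theta=\theta_j$. These solutions are complete in $L^2(Q^{p-1}dx)$, hence in $H^1$. Since $\ip{Hk}k=\sum_j(1-\theta_j)\ip k{e_j}_A^2$, the operator $H$ has Morse index one. The identity $H\varphi=-\lambda\varphi$ is checked by differentiation.

Next, $1-\theta_j=(j-1)(j+2n+2)/[(n+j)(n+j+1)]$ and $b^2=\int pQ^{p-1}(Q')^2$. In terms of Euler's function this gives
\[
\Pi=\frac{\Gamma(n+2)\Gamma(n+3)}{\Gamma(2n+4)}=\frac{\sqrt\pi\,\Gamma(n+3)}{2^{2n+3}\,\Gamma(n+\frac52)},
\qquad b^2=\frac{Q(0)^2\sqrt\pi\,\Gamma(n+3)}{2n\,\Gamma(n+\frac52)} .
\]
Therefore $b^2/[(p-1)\Pi]=2\cdot4^nQ(0)^2=2(2p+2)^{2/(p-1)}$, and \eqref{kappa} agrees with \eqref{Gamma}.
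\end{proof}

First order perturbation of $\theta_1$ shows that $\delta^{-1}\det[(H+\delta)(A+\delta)^{-1}]\to(1-p)\Pi\|Q'\|_{L^2}^2/b^2$ as $\delta\to0$. So \eqref{kappa} is indeed Langer's expression \eqref{langer}.

We also need a global property of $Q$. For an interval $I$ put
\[
N_I(w)=\mathcal N\Big(\int_I\frac{w_+^{p+1}}{p+1}\Big),\qquad \mathcal N(s)=m\,(s/F_*)^{\frac1{p+1}},
\]
and note that
\begin{equation}\label{Nexp}
\mathcal N(F_*+s)=m+s-\frac p{2m}s^2+O(|s|^3).
\end{equation}
The sharp Sobolev inequality on the line says that $N_\R(w)\le\sqrt m\|w\|_A$. Its extremals are the positive multiples of the $Q_y$, and normalized extremizing sequences are relatively compact in $H^1$ up to translations \cite{Li}. The next lemma is a stability estimate of the kind proved in \cite{BE,CFL}.

\begin{lema}\label{lem:stab}
There is $c_*\in(0,1)$ such that, for all compact intervals $I\ni0$ and all $w\in H^1(\R)$,
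\[
\Theta_I(w):=N_I(w)-\max_{y\in I}\ip{Q_y^p}w\le\frac{1-c_*}2\|w-Q\|_A^2 .
\]
\end{lema}

\begin{proof}
Let $\mathcal J_I(w)=\frac12\|w\|_A^2+\frac m2-N_I(w)$ and $\delta_I(w)=\min_{y\in I}\|w-Q_y\|_A$. Then $\Theta_I=\frac12\delta_I^2-\mathcal J_I$, so it suffices to show that $\mathcal J_I\ge c\delta_I^2$. The Sobolev inequality gives $\mathcal J_I\ge\mathcal J_\R\ge\frac12(\|w\|_A-\sqrt m)^2$. This settles the case in which $\mathcal J_I(w)$ exceeds any given positive constant.

If $\mathcal J_I(w)$ is small, compactness shows that $w$ is close to a translate of $Q$. Let $Q_y$ be a nearest one. Then $N_I(Q_y)$ is close to $m$. This forces $y\in I$, since otherwise $N_I(Q_y)\le2^{-1/(p+1)}m$. Write $w(\cdot+y)-Q=\sum k_je_j$, so that $k_1=0$ and $\sum k_j^2=\delta_I^2$. Taylor's formula and \eqref{Nexp} give
\[
\mathcal J_\R(w)=\frac12k_0^2+\frac12\sum_{j\ge2}(1-\theta_j)k_j^2+o(\delta_I^2)\ge c\delta_I^2 .\qedhere
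\]
\end{proof}

\subsection{Blow-up and boundedness in a box}

Let $q=(p+1)/2$. We fix once and for all $0<\beta<\min\{1,Q(1)\}$ so small that
\begin{equation}\label{beta}
f(2\beta)\le\frac\beta2,\qquad f'(3\beta)\le\frac14,\qquad q\,(f(u)-\beta)\le f'(u)(u-2\beta)\quad\text{for all }u\in\R .
\end{equation}
The last condition reads $u_+^{p-1}(2p\beta-(p-q)u)\le q\beta$. It holds for small $\beta$ because the left side is at most $C\beta^p$.

\begin{lema}\label{lem:kaplan}
For each $K\ge0$ there is $M_K$ with the following property. Suppose that $Y\ge-K$ on $B$, and that $\int_Jv_B[Y](t)\ge M_K$ for some unit interval $J\subset I$ and some $t\in[t_0,t_0+\ell-1]$. Then $\M_B(Y)=\infty$.
\end{lema}

\begin{proof}
For $w\ge0$ and $s\le1$ we have $\int_Je^{-sA}w\ge c\int_Jw$. By Jensen's inequality, $y(s)=\int_Jv_B[Y](t+s)$ satisfies $y(s)\ge cM_K+c\int_0^s(y-K)_+^p$. If $M_K$ is large, this inequality has no bounded solution on $[0,1]$.
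\end{proof}

\begin{lema}\label{lem:data}
For $u_0\in D_0$ there are $\delta_0,M>0$ such that $\M_B(\bar u^L+\delta_0)\le M$ for all large $L$ and all boxes of side at most $L/2$.
\end{lema}

\begin{proof}
Let $Y=e^{-tA}u_0$ on the line. Both $Y$ and $v[Y]$ are at most $\beta/2$ from some time $t_1$ on. If $\delta_0$ is small, $v[Y+2\delta_0]$ is bounded up to $t_1$ and is at most $\beta$ at that time. Afterwards the constant $\beta$ is a supersolution, so $v[Y+2\delta_0]$ is bounded on $\HH$. Since $|Y|\le Ce^{-c(t+|x|)}$, on each of the boxes $\bar u^L$ differs from a translate of $Y$ by $O(e^{-cL})$.
\end{proof}

Survival with a margin implies a quantitative bound. The concave change of unknown used to prove this comes from \cite{BC,BCMR}.

\begin{lema}\label{lem:margin}
Let $0<\eta\le1\le K$. If $Y\le K$ on $B$ and $\M_B(Y+\eta)<\infty$, then $\M_B(Y)+K\le C(K^p/\eta)^{1/(p-1)}$, where $C=C(p)$.
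\end{lema}

\begin{proof}
Let $w=v_B[Y+\eta]$, $\delta=K^{1-p}-(K+\eta)^{1-p}\ge c\eta K^{-p}$ and
\[
\Psi(s)=\big[(s+K+\eta)^{1-p}+\delta\big]^{-\frac1{p-1}}-K .
\]
Then $\Psi(0)=0$ and $\Psi'=\omega^p$, where $\omega(s)=(\Psi(s)+K)/(s+K+\eta)$ is decreasing and at most $1$. So $\Psi$ is concave and $\Psi(s)\ge s\Psi'(s)$. Moreover,
\[
\omega(w)(w+Y+\eta)=\Psi(w)+K-\omega(w)(K-Y)\ge\Psi(w)+Y .
\]
It follows that $\LL\Psi(w)\ge\Psi'(w)\LL w\ge\1_Bf(\Psi(w)+Y)$. Hence $v_B[Y]\le\Psi(w)\le\delta^{-1/(p-1)}-K$.
\end{proof}

\subsection{From boxes to the circle}

Let $r\ge1$, $\ell\ge4r$ and $L,T\ge2\ell$. We use two families of boxes of side $\ell$, described by the corners $(t_0,\min I)$.
\begin{itemize}
\item The \emph{packing} $\B^-$ has corners $(i(\ell+r),j(\ell+r))$, with integers $0\le i<\lfloor T/(\ell+r)\rfloor$ and $0\le j<\lfloor L/(\ell+r)\rfloor$. Its boxes lie in $[0,T]\times\T_L$, at mutual distance at least $r$.
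\item The \emph{covering} $\B^+$ has corners $(i(\ell-2r),jL/\lceil L/(\ell-2r)\rceil)$, with integers $0\le i<\lceil T/(\ell-2r)\rceil$ and $j\in\mathbb Z$. Each of its boxes meets at most $C$ others. We count them modulo $L$.
\end{itemize}
The boxes with a given $i$ form a \emph{row}. The \emph{core} of $B$ is the set of its points at distance at least $r$ from $\HH\setminus B$, in the maximum norm. The cores of $\B^+$ cover $[0,T]\times\R$.

We prove two converses of \eqref{necessary}. In both of them $Y$ is continuous on $\HH$ and $L$-periodic. The first one needs an overlap $r$ which is polynomial in $1/\eta$.

\begin{prop}\label{prop:glue1}
Let $0<\eta\le1\le K$ and $r\ge C(p)\,\eta^{-1}(K^p/\eta)^{p/(p-1)}$. Suppose that $Y+\eta\le K$ on $B$ and $\M_B(Y+2\eta)<\infty$ for all $B\in\B^+$. Then $\tau(Y)>T$.
\end{prop}

\begin{proof}
Let $v_B=v_B[Y+\eta]=\KK f_B$, where $f_B=\1_Bf(v_B+Y+\eta)$. By Lemma \ref{lem:margin}, $f_B\le C(K^p/\eta)^{p/(p-1)}$. Take a partition of unity $(\chi_B)$ on $[0,T]\times\R$, with $\chi_B$ supported in $B$ and $C/r$-Lipschitz. Let $\bar v=\KK[\sum_B\chi_Bf_B]$. At any point $\zeta\in[0,T]\times\R$,
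\[
\bar v(\zeta)-\sum_B\chi_B(\zeta)v_B(\zeta)=\int\mathcal G(\zeta-\zeta')\sum_B\big(\chi_B(\zeta')-\chi_B(\zeta)\big)f_B(\zeta')\,d\zeta'\le\frac Cr\max_B\|f_B\|_\infty\le\eta .
\]
Since $f$ is convex and nondecreasing, $f(\bar v+Y)\le\sum_B\chi_Bf_B$. So $\bar v$ is a bounded supersolution on $[0,T]\times\R$.
\end{proof}

When $Y$ is small most of the time, a logarithmic overlap is enough.

\begin{defi}\label{def:good}
Let $K,M\ge1$ and $0<\eta\le\beta/2$. A box $B$ is \emph{good} for $Y$ if
\begin{enumerate}[(a)]
\item $Y\le K$ on $B$;
\item at most $K$ slabs of $B$ contain a point where $Y>\beta/2$;
\item $\M_B(Y+2\eta)\le M$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:glue2}
There is $C_0=C_0(p,K,M)$ such that, if $r\ge C_0|\log\eta|$ and all boxes of $\B^+$ are good for $Y$, then $\tau(Y)>T$.
\end{prop}

\begin{proof}
Let $v_B=v_B[Y+\eta]$ and $u_B=Y+\eta+v_B$. Then $u_B\le K+M+1$ on $B$.

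\smallskip
\noindent\textbf{1}. We first show that droplets cannot linger in a good box: $u_B\le3\beta$ on $B$, except for a set of times of measure at most $C|\log\eta|$. In the spirit of \cite{FM}, we compare a power of the solution with a supersolution of the linearized equation.

The function $\psi=\eta+v_B[Y+2\eta]-v_B$ takes values in $[\eta,M+1]$. By convexity,
\[
\LL\psi=\eta+\1_B\big(f(u_B+\psi)-f(u_B)\big)\ge\1_Bf'(u_B)\,\psi .
\]
Let $[t',t]\subset[t_0,t_0+\ell]$ be such that $Y\le\beta/2$ on $[t',t]\times I$. There $u_B-2\beta\le v_B-\beta$. By \eqref{beta}, the function $\phi=(v_B-\beta)_+^q$ satisfies on $[t',t]\times\R$
\[
\LL\phi\le q(v_B-\beta)_+^{q-1}\big(\1_Bf(u_B)-\beta\big)-(q-1)\phi\le\big(\1_Bf'(u_B)-(q-1)\big)\phi .
\]
The comparison principle gives
\[
\phi(t)\le e^{-(q-1)(t-t')}\,\|\phi(t')\|_\infty\,\psi(t)/\eta .
\]
The right side vanishes if $t'=t_0$, and it is at most $\beta^q$ if $t-t'\ge C|\log\eta|$. In both cases $u_B(t)\le3\beta$ on $I$. The claim now follows from (b).

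\smallskip
\noindent\textbf{2}. Let $v=v[Y]$ and $u=Y+v$. We show that $u<u_B$ on the core of every $B\in\B^+$, at all times $t\le T$ with $t<\tau(Y)$. This bounds $u$ and proves the proposition.

Otherwise there is a first time $t^*$ at which $u(t^*,x^*)\ge u_B(t^*,x^*)$ at a point of the core of some $B$. Let $w=v-v_B$, so that $w(t^*,x^*)\ge\eta$. Before $t^*$ we have $u\le K+M+1$ everywhere, hence $w\le v\le C$. Every point of $B$ before time $t^*$ lies in the core of one of the boxes that meet $B$. By Step 1, at these points $f'(u)\le\frac14+a(t)$, where $a\ge0$ is bounded and $\int a\le C|\log\eta|$. By convexity,
\[
\LL w=f(u)-f(u_B)\le f'(u)(w-\eta)\le\big(\tfrac14+a(t)\big)w_+ .
\]
Let $t'=\max\{t^*-r,0\}$. The rectangle $[t',t^*]\times[x^*-r,x^*+r]$ lies in $B$, and on it
\[
\bar w(t,x)=C\exp\Big(\int_{t'}^ta-\frac r2\Big)\Big(e^{(t^*-t)/2}+2\cosh\frac{x-x^*}2\Big)
\]
satisfies $\LL\bar w\ge(\frac12+a)\bar w$. It dominates $w$ on the parabolic boundary; if $t'=0$ we use here that $w(0)=0$. Hence $\eta\le w(t^*,x^*)\le C\eta^{-C}e^{-r/2}$, which is false if $C_0$ is large.
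\end{proof}

\section{The explosion rate at fixed noise}\label{sec:fixed}

We start with two properties of the linear fields. The first one compares $X^L$ with $X$.

\begin{lema}\label{lem:couple}
Let $B=[t_0,t_0+\ell]\times I$ be a box with $\ell\le L/2$. We can couple $X^L$ with two copies $X,X'$ of the stationary field in such a way that $X^\infty=(X+X')/2$ satisfies
\[
E\|X^L-X^\infty\|_B\le C\ve e^{-cL},\qquad E\|X^\infty-X\|_B\le C\ve\ell e^{-t_0/2}.
\]
Moreover, $E\|X\|_B+E\|X^L\|_B\le C\ve\ell$.
\end{lema}

\begin{proof}
We may assume that $I$ is centered at $0$. Let $X^\infty=\ve\KK[\1_\HH\dot W]$. Then $X(t)=X^\infty(t)+e^{-tA}X(0)$, with independent summands. So $X'(t)=X^\infty(t)-e^{-tA}X(0)$ has the law of $X$ on $\HH$. The second estimate follows from $E\sup_x|X(0,x)|/(1+|x|)\le C\ve$.

Drive $X^L$ by the restriction of $\dot W$ to $|x|\le L/2$. On $B$, the difference $X^L-X^\infty$ is a Wiener integral which involves $\mathcal G(t,x)$ only for $|x|\ge L/4$. There $\mathcal G$ is smooth, and each of its derivatives is $O(e^{-c(|t|+|x|)})$. The It\^o isometry and Sobolev's embedding give the first estimate. The last one follows by splitting $B$ into $\ell^2$ unit squares, on each of which $E\sup X^2\le C\ve^2$.
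\end{proof}

The second property is that the boxes of the packing are almost independent.

\begin{lema}\label{lem:decouple}
We have
\[
-\log P_{u_0}(\tau>T)\ge\frac1{1+C/r}\sum_{B\in\B^-}-\log P\big(\M_B(Y^L)<\infty\big).
\]
\end{lema}

\begin{proof}
By \eqref{necessary} it suffices to check the hypothesis of (G4), with $\vartheta=1+C/r$, for the restrictions of $X^L$ to the boxes. Take cutoffs $0\le\chi_B\le1$ on $\R\times\T_L$ with disjoint supports, equal to $1$ on $B$, and with first and second derivatives $O(1/r)$. For $k$ in the Cameron--Martin space, the energy inequality gives $\|k\|_{L^2}+\|\partial_xk\|_{L^2}\le2\|\LL k\|_{L^2}$. Hence $\sum_B|\chi_Bk|^2\le(1+C/r)|k|^2$. If $l_B$ is a combination of evaluations in $B$, then
\[
\sum_Bl_B(k)=\sum_Bl_B(\chi_Bk)\le\Big(\sum_B\Var l_B(X^L)\Big)^{1/2}(1+C/r)^{1/2}|k| .
\]
The supremum of the left side over $|k|\le1$ is the standard deviation of $\sum_Bl_B(X^L)$.
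\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\underline\gamma$ and $\overline\gamma$ be the lower and upper limits of $-(LT)^{-1}\log P_{u_0}(\tau>T)$. For a box $B$ of side $\ell\ge16$ and $\eta\in\R$ put
\[
a_\ell(\eta)=-\ell^{-2}\log P\big(\M_B(X+\eta)<\infty\big).
\]
The law of $X$ has full support in $C(B)$. Also $\M_B(Y)=0$ for $Y\le0$, while $\M_B(Y)=\infty$ for large positive $Y$ by Lemma \ref{lem:kaplan}. Thus $0<a_\ell(\eta)<\infty$.

Fix $\ell$, $r=\sqrt\ell$ and $0<\eta<\min\{1,\delta_0/4\}$. In the coupling of Lemma \ref{lem:couple},
\begin{equation}\label{close}
P(\|Y^L-X\|_B>\eta)\to0\qquad\text{as }\min\{L,t_0\}\to\infty .
\end{equation}
Lemma \ref{lem:decouple} therefore gives
\begin{equation}\label{lowerrate}
\underline\gamma\ge\frac{\ell^2\,a_\ell(-\eta)}{(1+C/r)(\ell+r)^2}>0 .
\end{equation}

For the opposite bound take $K=\log\ell$. If $\ell$ is large, Proposition \ref{prop:glue1} applies and $P(X+2\eta\le K\text{ on }B)\ge\frac12$. The events
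\[
\mathcal E_B=\{Y^L+\eta\le K\text{ on }B,\ \M_B(Y^L+2\eta)<\infty\}
\]
are decreasing, so (G3) gives $P_{u_0}(\tau>T)\ge\prod_{B\in\B^+}P(\mathcal E_B)$. By \eqref{close} and (G3), the lower limit of $P(\mathcal E_B)$ as $\min\{L,t_0\}\to\infty$ is at least $\frac12e^{-\ell^2a_\ell(3\eta)}$. In any fixed row, Lemma \ref{lem:data} gives $P(\mathcal E_B)\ge P(\|X^L\|_B\le\delta_0/2)$, and this stays bounded away from zero as $L\to\infty$ by Lemma \ref{lem:couple}. So a fixed number of rows does not contribute to the limit, and
\begin{equation}\label{upperrate}
\overline\gamma\le\frac{\ell^2a_\ell(3\eta)+\log2}{(\ell-2r)^2}<\infty .
\end{equation}

By (G2), $|\sqrt{a_\ell(\eta')}-\sqrt{a_\ell(0)}|\le C|\eta'|/\ve$ for all $\ell$ and $\eta'$. Letting $\ell\to\infty$ and then $\eta\to0$ in \eqref{lowerrate} and \eqref{upperrate}, we find
\[
\limsup_{\ell\to\infty}a_\ell(0)\le\underline\gamma\le\overline\gamma\le\liminf_{\ell\to\infty}a_\ell(0).
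\]
Hence the limit exists and does not depend on $u_0$.
\end{proof}

\section{Explosions in a box of logarithmic size}\label{sec:box}

From now on $\ve\to0$. We put $\sigma=\ve/\sqrt2$ and $\Lambda=|\log\sigma|$. The side $\ell=\ell_\ve$ satisfies
\begin{equation}\label{ell}
\ell/\Lambda\to\infty,\qquad \ell\le\Lambda^2 .
\end{equation}
The goal of this section is the following estimate.

\begin{teo}\label{thm:box}
There is $M_0$ such that, for every $M\ge M_0$ and uniformly in $|\eta|\le5\sigma^3$, both
\[
P\big(\M_B(X+\eta)=\infty\big)\qquad\text{and}\qquad P\big(\M_B(X+\eta)>M\big)
\]
are equal to $(1+o(1))\,\Gamma_\ve\ell^2$.
\end{teo}

Since $\Delta<m$, events of probability at most $e^{-(m-o(1))/2\sigma^2}$ are negligible compared with $\Gamma_\ve$. Here is a first example.

\begin{lema}\label{lem:typical}
There is $K$ such that the following holds for $Y=X$ and for $Y=X^L$ with $L\ge2\ell$. With probability at least $1-e^{-2m/\sigma^2}$, we have $\|Y\|_B\le K$ and at most $K$ slabs of $B$ contain a point where $|Y|>\beta/4$.
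\end{lema}

\begin{proof}
By (G1) and Lemma \ref{lem:couple}, with this probability $Y=k+O(\ve\ell)$ on $B$, where $\|\LL k\|_{L^2}\le C$. Now
\[
\|k(t)\|_\infty\le C\int_{s<t}\big(1+(t-s)^{-1/4}\big)e^{-(t-s)}\|\LL k(s)\|_{L^2}\,ds .
\]
By the Cauchy--Schwarz inequality, the maxima of $k^2$ over the slabs have a sum bounded by $C$.
\end{proof}

\subsection{Truncation, killing and the flux identity}\label{sec:flux}

Let $K$ be as in Lemma \ref{lem:typical} and $M_K$ as in Lemma \ref{lem:kaplan}. We set
\[
M_1=M_K+K+Q(0)+1,\qquad M_0=M_1+K+2,\qquad Q^{(s)}=(1-s)Q+s\beta .
\]
Choose $s_1>0$ such that $Q^{(-s_1)}\ge M_1+2$ on $[-1,1]$. Let $\tilde f\le f$ be a nondecreasing $C^1$ function, bounded together with its derivative, and equal to $f$ up to the level $M_0+K+(1+s_1)Q(0)$. Given an interval $I$ of length $\ell$, we consider on $\R$ the equation
\begin{equation}\label{trunc}
\LL u=\1_I\tilde f(u)+\ve\dot W .
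\end{equation}
It defines a Markov process in $\mathsf E=L^2(\R,e^{-|x|}dx)$. Let $\nu$ be the law of $X(0)$, and put
\[
\F(u)=\int_I\int_0^{u(x)}\tilde f(s)\,ds\,dx,\qquad \rho=e^{-\F/\sigma^2},\qquad \mu=\rho^{-1}\nu .
\]
The measure $\mu$ is finite, and $\mu\ge\nu$.

Fix a smooth nondecreasing function $\chi$ which vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $1$ on $[1,\infty)$. The potential well is represented by
\[
h=\chi\big((F_*-\F)/\sigma\big).
\]
Explosion is represented by killing at a rate $V$, which is either of
\[
V_1(u)=\sigma^{-1/2}\chi\big(\|(u-M_1)_+\|_{L^2(I)}\big),\qquad
V_2(u)=\sigma^{-1/2}\sum_J\chi\Big(\int_Ju-M_1\Big).
\]
Here $J$ runs over the partition of $I$ into unit intervals. We write
\[
P_t\phi(u)=E_u\Big[\phi(u(t))\exp\Big(-\int_0^tV(u(s))\,ds\Big)\Big].
\]

Let $\mathcal C$ be the class of bounded, Lipschitz and G\^ateaux differentiable functions on $\mathsf E$, and let $D$ be the gradient with respect to $\ip\cdot\cdot$. The class contains $h$, $\rho$ and $V$. It is preserved by $P_t$, because the solution map of \eqref{trunc} is Lipschitz and G\^ateaux differentiable. The next lemma gathers standard properties of gradient systems.

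\begin{lema}\label{lem:identity}
For $\phi,\psi\in\mathcal C$ and $T>0$ we have $\int\psi P_T\phi\,d\mu=\int\phi P_T\psi\,d\mu$ and
\begin{equation}\label{identity}
\int\psi\,(\phi-P_T\phi)\,d\mu=\int_0^T\!\!\int\Big(\sigma^2\ip{D\psi}{DP_t\phi}+V\psi\,P_t\phi\Big)d\mu\,dt .
\end{equation}
If $0\le\phi\le1$, then
\begin{equation}\label{gradient}
\|DP_t\phi\|_{L^2}\le C\sigma^{-1}\min\{t,1\}^{-1/2}.
\end{equation}
\end{lema}

\begin{proof}
Let $G\in\mathcal C$ and $k=\psi/\rho$. Both $k$ and its derivative have all moments under $\nu$. The covariance operator between $X(0)$ and $X(s)$ is $\sigma^2A^{-1}e^{-sA}$. Gaussian interpolation thus gives the usual formula for the Ornstein--Uhlenbeck form,
\[
\lim_{s\downarrow0}s^{-1}E\big[k(X(0))\big(G(X(0))-G(X(s))\big)\big]=\sigma^2\int\ip{Dk}{DG}\,d\nu .
\]
The solution of \eqref{trunc} started at $X(0)$ is $u(s)=X(s)+sD\F(X(s))+o(s)$ in $L^2(\R)$, and $(u(s)-X(s))/s$ is bounded. Using the stationarity of $X$, we get
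\[
\lim_{s\downarrow0}s^{-1}\int k\,(G-P_sG)\,d\nu=\int\Big(\ip{\sigma^2Dk-kD\F}{DG}+kVG\Big)d\nu .
\]
Since $\sigma^2Dk-kD\F=\sigma^2\rho^{-1}D\psi$, taking $G=P_t\phi$ and integrating in $t$ gives \eqref{identity}. By \eqref{identity}, the function $(s,t)\mapsto\int P_s\psi\,P_t\phi\,d\mu$ is locally Lipschitz and has equal partial derivatives. So it depends only on $s+t$, which proves the symmetry.

For \eqref{gradient}, let $e\in L^2(\R)$ and $t'=\min\{t,1\}$. The process $u(s)+(1-s/t')_+e^{-sA}e$ starts at $u(0)+e$ and equals $u(s)$ from time $t'$ on. It solves \eqref{trunc} with an additional adapted drift, supported in $[0,t']$ and of $L^2(\R)$-norm at most $C\|e\|_{L^2}/t'$. By Girsanov's theorem and Pinsker's inequality, removing this drift changes the law of the path by at most $C\|e\|_{L^2}/(\sigma\sqrt{t'})$ in total variation. Finally, the integrals of $V$ along the two processes differ by at most $\|e\|_{L^2}/\sigma$, because $\|DV\|_{L^2}\le1/\sigma$.
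\end{proof}

We will use \eqref{identity} with $\psi=h$. The gradient of $h$ is supported in the layer
\[
\Sigma=\{u:|\F(u)-F_*|\le\sigma\},
\]
where $\mu$ concentrates near the translates of $Q$. So we need to understand $P_t\phi$ and $\mu$ at distance $\sigma$ from $Q$.

\subsection{The escape from the critical droplet}

Write $X=\sigma Z$ and $z=Z(0)$. The law of $Z$ does not depend on $\sigma$, and $z$ has covariance $A^{-1}$. Put $c_1=\beta/(2Q(0))$ and $C_1=4+1/c_1$. We say that $I=I_\ve$ is \emph{wide} if it contains $[-C_1\Lambda,C_1\Lambda]$. In that case $Q\le C\sigma^4$ outside $I$. Let $\Phi$ be the standard normal distribution function.

\begin{prop}\label{prop:escape}
Let $I$ be wide, let $t=t_\ve\in[C_1\Lambda,\ell]$, and let $\phi=\rho$ or $\phi=1-h$, so that $\phi(0)=1$ or $\phi(0)=0$ respectively. Then, for almost every $z$,
\[
P_t\phi(Q+\sigma z)\longrightarrow G_0(z):=\phi(0)\,\Phi\big(-\sqrt\lambda\,\ip\varphi z\big).
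\]
\end{prop}

\begin{proof}
The solution started at $Q+\sigma z$ is $u=X+v$, where $\LL v=\1_I\tilde f(v+X)$ and $v(0)=Q$. We fix a realization of $Z$ with at most linear growth on $\R^2$, and let constants in the error terms depend on it. For small $\sigma$ we have $|X|\le\sigma\Lambda^3$ on $[0,\ell]\times I$.

\smallskip
\noindent\textbf{1}. Define $t_1$ by $e^{\lambda t_1}=\Lambda^4$, and let $w=(v-Q)/\sigma$. Since $|\LL w|\le C(|w|+\Lambda^3)$, Gronwall's lemma gives $\|w\|_\infty\le\Lambda^C$ on $[0,t_1]$. As $f'$ is locally H\"older continuous and $Q$ is small outside $I$, on this time interval
\[
\partial_tw+Hw=pQ^{p-1}Z+O(\sigma^c)\qquad\text{in }L^\infty(\R).
\]
The error term contributes $O(\sigma^c\Lambda^C)$ to $w(t_1)$. On the orthogonal complement of $\varphi$ we have $H\ge0$, so there $e^{-sH}$ maps $L^2$ to $H^1$ with norm at most $C(1+s^{-1/2})$. Also $pQ^{p-1}\varphi=(A+\lambda)\varphi$. Duhamel's formula now gives, uniformly on $\R$,
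\[
v(t_1)=Q+\sigma\Lambda^4\big(\zeta\varphi+o(1)\big),\qquad \zeta=\int_0^\infty e^{-\lambda s}\ip{(A+\lambda)\varphi}{Z(s)}\,ds .
\]
By It\^o's formula, $\zeta=\ip\varphi z+\sqrt2\int_0^\infty e^{-\lambda s}\,d\ip\varphi{W(s)}$. Given $z$, it is normal with mean $\ip\varphi z$ and variance $1/\lambda$. It therefore suffices to show that $\phi(u(t))\exp(-\int_0^tV)$ tends to $\phi(0)$ if $\zeta<0$, and to $0$ if $\zeta>0$.

\smallskip
\noindent\textbf{2}. We construct barriers. Suppose that $\beta|s|\ge\sigma\Lambda^3$. On $I$ we write $Q^{(s)}+X=(1-s)Q+s(\beta+X/s)$, where $0\le f(\beta+X/s)\le\beta/2$. Convexity gives
\[
\1_I\tilde f(Q^{(s)}+X)-AQ^{(s)}\ \begin{cases}\le-\beta s/2,&0<s\le1,\\ \ge\beta|s|/2,&-s_1\le s<0.\end{cases}
\]
Outside $I$ these inequalities hold because $AQ^{(s)}=(1-s)Q^p+s\beta$ and $Q^p\le C\sigma^4$. Since $|\partial_sQ^{(s)}|\le Q(0)$, the function $Q^{(s(t))}$ is a supersolution in the first case, and a subsolution in the second, whenever $|\dot s|\le c_1|s|$.

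Choose $c_2>0$ so small that $\varphi+c_2(\beta-Q)\ge c_2\beta/2$ on $\R$, and let $s(t_1)=-c_2\zeta\sigma\Lambda^4$. Then
\[
Q^{(s(t_1))}-v(t_1)=-\zeta\sigma\Lambda^4\big(\varphi+c_2(\beta-Q)+o(1)\big)
\]
has the sign of $-\zeta$ everywhere. Let $\dot s=c_1s$ until $s$ reaches $1$ or $-s_1$, and keep $s$ constant afterwards. The final value is reached before time $(1+1/c_1)\Lambda$.

\smallskip
\noindent\textbf{3}. If $\zeta>0$, then from that time on $u\ge M_1+1$ on $[-1,1]$. So $V(u)\ge\sigma^{-1/2}$, and $\int_0^tV\to\infty$.

If $\zeta<0$, then $u\le M_1$ on $[0,\ell]\times I$, so $V(u)=0$ throughout. Moreover $v\le\beta$ at time $(1+1/c_1)\Lambda$. A spatially constant function $y$ with $\sigma\Lambda^3\le y\le\beta$ and $\dot y\ge-y/2$ is a supersolution. Hence $v\le\sigma\Lambda^3$ after a further time $2\Lambda$. It follows that $\F(u(t))\le\ell(2\sigma\Lambda^3)^{p+1}=o(\sigma^2)$, and so $\phi(u(t))\to\phi(0)$.
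\end{proof}

\subsection{The Gibbs measure near the critical droplets}

To deal with translations we use a change of measure like the one in \cite{SY}. Put
\[
\mathcal D(u)=\frac1\sigma\int_Ie^{\ip{Q_y^p}u/\sigma^2}dy,\qquad R(u)=\frac{e^{(\F(u)-F_*+m)/\sigma^2}}{\mathcal D(u)} .
\]
Multiply and divide by $\mathcal D$, and apply the Cameron--Martin formula for each point of $I$. For bounded measurable $\Xi$ this gives
\begin{equation}\label{tilt}
\int\Xi\,d\mu=\frac1\sigma e^{-\Delta/2\sigma^2}\int_IE\big[(\Xi R)(Q_x+\sigma z)\big]\,dx .
\end{equation}
To study the integrand we translate $x$ to the origin. So we assume that $0\in I\subset[-\ell,\ell]$, and we write $u=Q+\sigma z$.

We regard $z$ as a Gaussian vector for the norm $\|z\|_*=\sup|z(x)|/(1+|x|)$. Its Cameron--Martin norm is $\|\cdot\|_A$, and $z=\sum\xi_je_j$ with independent standard normal coefficients $\xi_j=\ip{Ae_j}z$. Let $\Omega_\sigma=\{\|z\|_*\le\sigma^{-2/3}\}$.

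\begin{prop}\label{prop:laplace}
For small $\sigma$ the following statements hold, the first two uniformly in $I$.
\begin{enumerate}[(i)]
\item $E\big[R(u)\1_\Sigma(u)\1_{\Omega_\sigma^c}\big]\le e^{-1/\sigma}$.
\item $E\big[R(u)^{1+c}\1_\Sigma(u)\1_{\Omega_\sigma}\big]\le C$.
\item If $I$ is wide, then almost surely
\[
\frac{\F(u)-F_*}\sigma\to\sqrt m\,\xi_0,\qquad R(u)\to R_0:=\frac b{\sqrt{2\pi}}\exp\Big(\frac12\sum_{j\ne1}\theta_j\xi_j^2\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{Nexp} and $\tilde f\le f$, on $\Sigma$ we have
\begin{equation}\label{layer}
\F(u)-F_*+m\le\mathcal N(\F(u))+C\sigma^2\le N_I(u)+C\sigma^2 .
\end{equation}

(i) The function $y\mapsto\ip{Q_y^p}u$ is $C\ell(1+\sigma\|z\|_*)$-Lipschitz on $I$. Restrict the integral in $\mathcal D$ to an interval of length $\sigma^2$ containing its maximum point. On $\Sigma$ we obtain
\[
\log R(u)\le\sigma^{-2}\Theta_I(u)+C\ell(1+\sigma\|z\|_*).
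\]
Write $z=k+z'$ with $\|k\|_A=\dd=\dd(z)$ and $\|z'\|_*\le C$. The functional $\Theta_I$ is $C\ell^2$-Lipschitz for $\|\cdot\|_*$, so Lemma \ref{lem:stab} gives
\[
\sigma^{-2}\Theta_I(u)\le\tfrac12(1-c_*)\dd^2+C\ell^2/\sigma .
\]
We have $\|z\|_*\le C(1+\dd)$, so $\dd\ge c\sigma^{-2/3}$ outside $\Omega_\sigma$. There all the error terms are $o(\dd^2)$, and $\log R\le\frac12(1-c_*/2)\dd^2$. By (G1) the expectation is at most $\exp(-c\sigma^{-4/3})$.

\smallskip
(ii) Let $\mathfrak e$ denote any quantity bounded by $o(1)(1+\|z\|_*^2)$ on $\Omega_\sigma$, with a deterministic $o(1)$. On $\Omega_\sigma$ we have $|\sigma z|\le2\ell\sigma^{1/3}$ in $[-\ell,\ell]$. Since $f'$ is locally H\"older continuous, Taylor's formula gives
\begin{equation}\label{taylor}
\int_{I'}\frac{u_+^{p+1}}{p+1}=F_*+\sigma\sqrt m\,\xi_0+\frac{\sigma^2}2\sum_{j\ge0}\theta_j\xi_j^2+\sigma^2\mathfrak e
\end{equation}
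for every interval $I'$ with $[-C_1\Lambda,C_1\Lambda]\subset I'\subset[-\ell,\ell]$. Insert this in \eqref{Nexp}. Since $\theta_0=p$, the terms in $\xi_0^2$ cancel, and
\begin{equation}\label{Nbound}
N_I(u)\le N_{[-\ell,\ell]}(u)=m+\sigma\sqrt m\,\xi_0+\frac{\sigma^2}2\sum_{j\ge1}\theta_j\xi_j^2+\sigma^2\mathfrak e .
\end{equation}
Next, for $|y|\le1$,
\begin{equation}\label{overlap}
\ip{Q_y^p}u=m+\sigma\sqrt m\,\xi_0-\tfrac12\|Q_y-Q\|_A^2+\sigma yb\,\xi_1+O(\sigma y^2\|z\|_*),
\end{equation}
and $\|Q_y-Q\|_A\le b|y|$. On $\Omega_\sigma$ we have $\F(u)=\F(Q)+o(1)$, so $u\in\Sigma$ is possible only if $[-1,1]\subset I$. We may therefore restrict the integral in $\mathcal D$ to $|y-\sigma\xi_1/b|\le\sigma$. This yields
\[
\log\mathcal D(u)\ge\sigma^{-2}m+\sigma^{-1}\sqrt m\,\xi_0+\tfrac12\xi_1^2-C+\mathfrak e .
\]
Together with \eqref{layer} and \eqref{Nbound}, we get $\log R\le C+\frac12\sum_{j\ge2}\theta_j\xi_j^2+\mathfrak e$. Since $\theta_2<1$ and $\sum\theta_j<\infty$, claim (ii) follows from H\"older's inequality and Fernique's theorem.

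\smallskip
(iii) Fix $z$. For small $\sigma$, formula \eqref{taylor} with $I'=I$ is an expansion of $\F(u)$. For all $y$ we have
\[
\ip{Q_y^p-Q^p}u\le-c\min\{y^2,1\}+C\sigma|y|\,\|z\|_* .
\]
So the range $1\le|y|\le\ell$ is negligible in $\mathcal D$. On $|y|\le1$ we put $y=\sigma s$ and use \eqref{overlap} with dominated convergence:
\[
e^{-m/\sigma^2-\sqrt m\xi_0/\sigma}\,\mathcal D(u)\to\int_\R e^{sb\xi_1-b^2s^2/2}\,ds=\frac{\sqrt{2\pi}}b\,e^{\xi_1^2/2}.\qedhere
\]
\end{proof}

We can now evaluate the flux through $\Sigma$.

\begin{prop}\label{prop:flux}
We have $\mu(\Sigma)\le C\Gamma_\ve\ell$. For $\phi=\rho$ or $\phi=1-h$, and $\ell-1\le T\le\ell$,
\[
\int h\,(\phi-P_T\phi)\,d\mu=\big(\phi(0)+o(1)\big)\,\Gamma_\ve\ell^2 .
\]
\end{prop}

\begin{proof}
The first claim follows from \eqref{kappa}, \eqref{tilt} and parts (i) and (ii) above. For the second we use \eqref{identity}. The killing term is negligible: if $hV\ne0$, then $\F\le F_*$ and $\max_Iu>K$, so
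\[
\int hV\,d\mu\le\ell\sigma^{-1/2}e^{(F_*-2m)/\sigma^2}=o(\Gamma_\ve).
\]
By \eqref{tilt}, the remaining term equals $\kappa^{-1}\Gamma_\ve\int_0^T\int_I\mathcal I(t,x)\,dx\,dt$. After translating $x$ to the origin, the integrand is
\[
\mathcal I=-E\Big[\chi'\Big(\frac{F_*-\F(u)}\sigma\Big)R(u)\,\ip{\1_I\tilde f(u)}{DG_\sigma(z)}\Big],\qquad G_\sigma(z)=P_t\phi(Q+\sigma z).
\]
The norm $\|\1_I\tilde f(u)\|_{L^2}$ is at most $C$ on $\Omega_\sigma$ and at most $C\sqrt\ell$ everywhere. By \eqref{gradient}, (i) and (ii), we have $|\mathcal I|\le C\min\{t,1\}^{-1/2}$. Since $\Lambda=o(\ell)$, it suffices to show that $\mathcal I\to\phi(0)\kappa$ along any sequence $\sigma\to0$ for which $I$ is wide and $t\in[C_1\Lambda,\ell]$.

Along such a sequence, $\1_I\tilde f(u)\to Q^p$ in $L^2(\R)$, uniformly on $\Omega_\sigma$. By Proposition \ref{prop:laplace}, the factor $\chi'R$ converges in $L^1(P)$ to $\chi'(-\sqrt m\xi_0)R_0$. The variables $\ip{Q^p}{DG_\sigma}$ are uniformly bounded, and they are derivatives of $G_\sigma$ in a fixed Cameron--Martin direction. Integrating by parts against smooth cylinder functions and using Proposition \ref{prop:escape}, we see that they converge weakly-$*$ in $L^\infty(P)$ to $\ip{Q^p}{DG_0}$. Writing $\mathfrak g_a$ for the centered normal density of variance $a$, we conclude that
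\begin{equation}\label{limitflux}
\mathcal I\to\phi(0)\,\ip{Q^p}\varphi\,E\big[\chi'(-\sqrt m\,\xi_0)\,R_0\,\mathfrak g_{1/\lambda}(\ip\varphi z)\big].
\end{equation}

To compute this, let $\alpha_j=\ip\varphi{e_j}$, so that $\ip\varphi z=\sum\alpha_j\xi_j$. Testing $H\varphi=-\lambda\varphi$ against $e_j$ gives $(1-\theta_j)\ip\varphi{e_j}_A=-\lambda\alpha_j$. Hence $\alpha_1=0$ and, using $\|\varphi\|_{L^2}=1$,
\[
\ip{Q^p}\varphi=\frac{\sqrt m\,\lambda\alpha_0}{p-1},\qquad \frac1\lambda+\sum_{j\ge2}\frac{\alpha_j^2}{1-\theta_j}=\frac{\alpha_0^2}{p-1}.
\]
Integrating first in the $\xi_j$ with $j\ge2$, the expectation in \eqref{limitflux} becomes
\[
\frac b{\sqrt{2\pi\Pi}}\int_\R\chi'(-\sqrt m\,\xi)\,\mathfrak g_{\alpha_0^2/(p-1)}(\alpha_0\xi)\,e^{(p-1)\xi^2/2}\frac{d\xi}{\sqrt{2\pi}}
=\frac{b\sqrt{p-1}}{(2\pi)^{3/2}\sqrt{m\Pi}\,\alpha_0}.
\]
So the limit in \eqref{limitflux} is $\phi(0)\kappa$.
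\end{proof}

\subsection{Proof of Theorem \ref{thm:box}}

Let $B=[0,\ell]\times I$. We proceed in two steps.

\smallskip
\noindent\textbf{1}. We compute the probability of being killed, starting from $\nu$. If $h(\sigma z)<1$, then $N_I(\sigma z)\ge m-C\sigma$. On the other hand, the Sobolev inequality gives $N_I(\sigma z)\le\sigma\sqrt m\,\dd(z)+C\sigma\ell^2$. By (G1),
\[
\nu(h<1)\le e^{-(m-o(1))/2\sigma^2}=o(\Gamma_\ve).
\]
By symmetry, $\int hP_T\rho\,d\mu=\int P_Th\,d\nu$. Therefore
\[
1-\int P_T1\,d\nu=\int(1-h)\,d\nu+\int h\,(\rho-P_T\rho)\,d\mu-\int P_T(1-h)\,d\nu .
\]
Let $\ell-1\le T\le\ell$. Since $\nu\le h\mu+(1-h)\nu$, Proposition \ref{prop:flux} with $\phi=1-h$ gives
\[
0\le\int P_T(1-h)\,d\nu\le\int h(1-h)\,d\mu+o(\Gamma_\ve\ell^2)\le\mu(\Sigma)+o(\Gamma_\ve\ell^2)=o(\Gamma_\ve\ell^2).
\]
Let $u=X+\tilde v$ be the solution of \eqref{trunc} started at $X(0)$. Proposition \ref{prop:flux} with $\phi=\rho$ now yields
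\begin{equation}\label{killed}
E\Big[1-\exp\Big(-\int_0^TV(u(t))\,dt\Big)\Big]=(1+o(1))\,\Gamma_\ve\ell^2 .
\end{equation}

\smallskip
\noindent\textbf{2}. We compare killing with explosion. By Lemma \ref{lem:typical} we may work on the event $\|X\|_B\le K$.

Take $V=V_2$ and $T=\ell-1$. If $\int_0^TV>0$, then $\int_J\tilde v(t)\ge M_K$ for some $J$ and some $t\le\ell-1$. Since $v_B[X]\ge\tilde v$, Lemma \ref{lem:kaplan} shows that $\M_B(X)=\infty$. By \eqref{killed},
\[
P(\M_B(X)=\infty)\ge(1-o(1))\,\Gamma_\ve\ell^2 .
\]

Now take $V=V_1$ and $T=\ell$, and suppose that $\M_B(X)>M_0$. The functions $v_B[X]$ and $\tilde v$ agree until they reach the level $M_0$. By the maximum principle this happens at a point of $B$. As $\tilde f$ is bounded, $\tilde v$ has a modulus of continuity independent of $\ve$. Hence $u\ge M_1+1$ on a square of fixed size in $B$, and $\int_0^TV\ge c\sigma^{-1/2}$. By \eqref{killed},
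\[
P(\M_B(X)>M_0)\le(1+o(1))\,\Gamma_\ve\ell^2 .
\]

This proves the theorem for $\eta=0$. The logarithms of both probabilities are $O(\sigma^{-2})$. By (G2), a shift by $|\eta|\le5\sigma^3$ changes these logarithms by $O(\ell\sigma)=o(1)$. \qed

\section{Metastable behavior in large volumes}\label{sec:meta}

\subsection{Proof of Theorem \ref{thm:main}}

Put $\eta=\sigma^3$. Choose $r$ and $\ell$ such that \eqref{ell} holds and
\[
\Lambda\ll r\ll\ell\ll\min\{L,T\}.
\]
Both $\B^-$ and $\B^+$ then have $(1+o(1))LT/\ell^2$ boxes. Only $o(LT/\ell^2)$ of them lie in the first row.

We use the coupling of Lemma \ref{lem:couple}, separately for each box. By (G1), the event $\|X^L-X^\infty\|_B>\eta$ has probability $o(\Gamma_\ve)$. Outside the first row we have $t_0\ge\ell/2$, so the same is true of the event $\|X^\infty-X\|_B>\eta$. Call a box \emph{exceptional} if $\|\bar u^L\|_B>\eta$. By the exponential decay of $e^{-tA}u_0$ in space and time, there are at most $C$ such boxes, all in the first row. There are none if $u_0=0$. All the estimates below are uniform in the box.

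\smallskip
\noindent\textbf{1}. For $B\in\B^-$ outside the first row, Theorem \ref{thm:box} gives
\[
P\big(\M_B(Y^L)=\infty\big)\ge P\big(\M_B(X-3\eta)=\infty\big)-o(\Gamma_\ve)=(1-o(1))\,\Gamma_\ve\ell^2 .
\]
By Lemma \ref{lem:decouple},
\begin{equation}\label{final1}
-\log P_{u_0}(\tau>T)\ge(1-o(1))\,\Gamma_\ve LT .
\end{equation}

\smallskip
\noindent\textbf{2}. Take $M\ge M_0$ for which Lemma \ref{lem:data} holds. By Lemma \ref{lem:typical} and the bound $|\bar u^L|\le Ce^{-t}$, we can choose $K$ in Definition \ref{def:good} so that (a) and (b) fail for $Y^L$ with probability $o(\Gamma_\ve)$. Let $\pi_B$ be the probability that $B\in\B^+$ is not good for $Y^L$. There are three cases.
\begin{itemize}
\item Outside the first row,
\[
\pi_B\le P(\M_B(X+5\eta)>M)+o(\Gamma_\ve)=(1+o(1))\,\Gamma_\ve\ell^2 .
\]
\item For a box of the first row which is not exceptional, we use $X^\infty=(X+X')/2$ and the convexity of $\M_B$. They give
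\[
\pi_B\le2P(\M_B(X+4\eta)>M)+o(\Gamma_\ve)\le3\Gamma_\ve\ell^2 .
\]
\item For an exceptional box, Lemma \ref{lem:data} gives $\pi_B\le P(\|X^L\|_B>\delta_0/2)+o(1)=o(1)$.
\end{itemize}
Being good is a decreasing event, and $r\gg|\log\eta|$. By Proposition \ref{prop:glue2} and (G3),
\[
-\log P_{u_0}(\tau>T)\le-\sum_{B\in\B^+}\log(1-\pi_B)\le(1+o(1))\,\Gamma_\ve LT+o(1).
\]
The last term comes from the exceptional boxes, so it is absent when $u_0=0$. Together with \eqref{final1}, this proves the theorem. \qed

\subsection{Langer's formula and the law of the explosion time}

\begin{proof}[Proof of Corollary \ref{cor:langer}]
By Theorem \ref{thm:rate}, for each $\ve$ we can choose $L=T\ge1/\ve$ so large that
\[
\Big|\frac{\log P_0(\tau>T)}{LT}+\gamma(\ve)\Big|\le\ve\Gamma_\ve .
\]
Theorem \ref{thm:main} applies to this choice and gives $\gamma(\ve)=(1+o(1))\Gamma_\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
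For $s>0$, the time $T=s/(\Gamma_\ve L)$ satisfies $T/|\log\ve|\to\infty$. By Theorem \ref{thm:main}, $P_{u_0}(\Gamma_\ve L\tau>s)\to e^{-s}$. That theorem holds for arbitrary functions $T_\ve$, so its error terms are uniform in $s\ge1$. Hence, for small $\ve$,
\[
P_{u_0}(\Gamma_\ve L\tau>s)\le e^{-s/2}\qquad\text{for all }s\ge1 .
\]
The convergence of all moments follows by dominated convergence.
\end{proof}

\end{document}
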